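\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,a4}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\sF}{{\mathbb F}}
\newcommand{\sZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\qed}{\rule{1ex}{1ex}}
\newcommand{\im}{\mbox{\rm im}\,}

\begin{document}
\title{Finite sections of groups and a residually finite group
with no coarse embedding into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finitely generated group need not have any non-trivial finite
quotient. To approximate it by finite groups nevertheless, we apply
the finite sections method to certain operators over its group
algebra and study the group generated by the resulting sequences.
There are two main results. First, every finitely generated group is
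the quotient of a finitely generated residually finite group by a
locally finite normal subgroup. Second, there is a finitely generated
residually finite group which does not embed coarsely into Hilbert
space. The latter strengthens Osajda's theorem on the existence of
residually finite non-exact groups. We also obtain periodic examples,
and we show that every countable amenable group is a quotient of a
residually finite amenable group.
\end{abstract}

\section{Introduction} \label{s1}

Residually finite groups are the groups which can be recovered from
finite data in the most direct way: they are the subgroups of
products of finite groups. It is natural to ask how far this
finiteness property restricts their large scale geometry. A basic
test is coarse embeddability. Let $\Delta$ be a finitely generated
group with word length $|\cdot|$. A map $f$ from $\Delta$ into a
Hilbert space is a {\em coarse embedding} if there are non-decreasing
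functions $\rho_\pm : [0, \infty) \to [0, \infty)$ with $\rho_-(t)
\to \infty$ as $t \to \infty$ such that
\begin{equation} \label{e1.1}
\rho_-(|x^{-1}y|) \le \|f(x) - f(y)\| \le \rho_+(|x^{-1}y|)
\quad \mbox{for all} \; x, \, y \in \Delta.
\end{equation}
This notion, due to Gromov, owes much of its importance to Yu's
theorem \cite{Yu} that coarsely embeddable groups satisfy the coarse
Baum--Connes conjecture. Every group whose reduced $C^*$-algebra is
exact embeds coarsely \cite{Oza}. So does every finitely generated
linear group \cite{GHW}, and these are the classical examples of
residually finite groups.

Groups without a coarse embedding are hard to construct. The first
ones were Gromov's random groups \cite{Gro}, which contain expanders
in a weak sense. Osajda \cite{Osa1} found groups which contain
expanders isometrically. Arzhantseva and Tessera \cite{ArT} gave
examples of another kind, namely permutational wreath products
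$\sZ/2\sZ \wr_G \Gamma$, where $G$ contains an expander and $\Gamma$
is a suitable group which maps onto $G$. None of these constructions
is known to yield a residually finite group. In particular, such a
wreath product can be residually finite only if $G$ is.

The closest earlier result is Osajda's construction \cite{Osa2} of
residually finite groups which are not exact, which solved Problem
10.4.6 of \cite{BrO}. These groups contain $\sZ/2\sZ$-homology covers
of graphs of large girth. Large girth rules out exactness, but it is
no obstacle to a coarse embedding; homology covers are in fact the
standard examples which separate the two properties \cite{AGS}. Thus
the question remained whether every finitely generated residually
finite group embeds coarsely into Hilbert space. To my knowledge, no
counterexample was known even in the larger class of sofic groups.

Our purpose is to answer this question. We show in Theorem
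\ref{t5.2} and Corollary \ref{c5.3} that {\em there is a finitely
generated residually finite group which does not embed coarsely into
Hilbert space}. The proof rests on a result about arbitrary groups,
Theorem \ref{t4.1}: {\em every group with $d$ generators is the
quotient of a residually finite group with $d$ generators by a
locally finite normal subgroup}. Recall that a group is locally
finite if all of its finitely generated subgroups are finite.

The idea behind this theorem is taken from Roch's work \cite{Roc} on
the Cuntz algebras $\cO_m$. These algebras have no non-zero
finite-dimensional representations. But the sequences $(P_n A P_n)$
of finite sections of the operators $A \in \cO_m$ generate a
subalgebra of a product of matrix algebras, and passage to the strong
limit maps this subalgebra onto $\cO_m$. Roch observed that a part of
the Cuntz relations survives the truncation exactly. After
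restricting $n$ to the powers of $m$, he identified the kernel of the
limit map, modulo zero sequences, with a corner of the tensor product
of a UHF-algebra and the compact operators. So an object without
finite quotients becomes a quotient of a residually finite one, with
a kernel that is built from finite pieces.

We carry out this scheme for an arbitrary finitely generated group.
The difficulty is that there are no distinguished relations to start
from, and that a relator may act on a finite section with an order
which grows with the size of the section. We therefore do not
truncate the translation operators themselves. We place them as
entries into operator matrices whose products vanish because of the
position of their zero entries. Relations of this kind hold for every
finite section, however large, and they keep the kernel locally
finite.

Section \ref{s2} fixes the notation and lists the facts which we
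quote. In Section \ref{s3} we construct the finite sections, and in
Section \ref{s4} we study the group which they generate. In Section
\ref{s5} we adjoin one further generator and prove that the extended
group has no coarse embedding, provided that the given group contains
an expander and the sections grow fast enough. Some consequences and
an open question conclude the paper.

Several other ideas are borrowed. Groups of sequences of finite
permutations go back to B. H. Neumann \cite{Neu}. Osajda \cite{Osa2}
also proceeds inductively, preserving at each step the finite
quotients found before, and the subgroups generated by squares which
occur below correspond to his homology covers. He obtains new finite
quotients from the theorems of Wise and Agol, which we do not need.
Our operators are, however, modelled on the standard reflection
representation of a right-angled Coxeter group, and on the way such
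groups are attached to hyperplanes in \cite{HaW}. The additional
generator in Section \ref{s5} is a residually finite substitute for
the lamp in the wreath products of \cite{ArT}, and the mechanism by
which a lamp obstructs an embedding is that of \cite{ArT} and of
Chifan and Ioana \cite{ChI}. The substitute leads to finite covers of
expanders, which need not be expanders. Proposition \ref{p5.4} deals
with this point.

\section{Preliminaries from group theory and geometry} \label{s2}
\subsection{Finite quotients of free groups} \label{ss21}

Throughout, $F$ is the free group on a finite set $S$, and $\pi : F
\to G$ is an epimorphism with kernel $N$. Let $F_r$ denote the set of
the words of length at most $r$, put $B_r := \pi(F_r)$, and let $N_r$
be the subgroup generated by $N \cap F_r$. The groups $N_r$ are
finitely generated, they increase with $r$, and their union is $N$.
They need not be normal in $F$, but conjugating their generators
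shows that
\begin{equation} \label{e2.1}
w^{-1} N_r w \subseteq N_{r + 2l} \quad \mbox{for} \; w \in F_l.
\end{equation}
We write $N_r^{(2)}$ for the subgroup generated by the squares of the
elements of $N_r$. It has finite index in $N_r$, because a finitely
generated group in which all squares are trivial is finite.

By a {\em finite quotient} we mean an epimorphism $q$ from $F$ onto a
finite group. We call $q$ {\em $r$-faithful} if
\begin{equation} \label{e2.2}
w \in F_r \quad \mbox{and} \quad q(w) \in q(N_r) \qquad
\mbox{imply} \qquad w \in N.
\end{equation}
Note that $q$ is not required to be trivial on $N_r$. An $r$-faithful
quotient is $r'$-faithful for every $r' \le r$. The first examples
come from M. Hall's device \cite{Hal} of completing partial
permutations.

\begin{lemma} \label{l2.1}
For every $r$, there is an $r$-faithful finite quotient.
\end{lemma}
{\bf Proof.} For $s \in S$, the map $g \mapsto g \pi(s)$ is a
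bijection from $B_r \cap B_r \pi(s)^{-1}$ onto $B_r \cap B_r \pi(s)$.
Extend it to a permutation of the finite set $B_r$. These
permutations define a right action of $F$ on $B_r$. Let $q$ be the
associated homomorphism, considered as a map onto its image.
Following a word letter by letter, we get $1 \cdot w = \pi(w)$ for
$w \in F_r$. In particular, the generators of $N_r$ fix the point 1,
and hence so does $N_r$. If $w \in F_r$ and $q(w) \in q(N_r)$, then
$w$ fixes 1 as well, so that $\pi(w) = 1$. \hfill \qed

\subsection{Expanders} \label{ss22}

We use the same letter for a graph and its vertex set. An {\em
expander} is a family of finite connected graphs of unbounded size
whose degrees are bounded above and whose Cheeger constants are
bounded away from zero. By the discrete Cheeger inequality (see, for
instance, \cite{NoY}), there is then a constant $\kappa > 0$ such that
every graph $\Theta$ of the family satisfies the {\em Poincar\'e
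inequality}
\begin{equation} \label{e2.3}
\frac{1}{|\Theta|^2} \sum_{v, v' \in \Theta}
\|\varphi(v) - \varphi(v')\|^2 \le \kappa^2 \max_{v \sim v'}
\|\varphi(v) - \varphi(v')\|^2
\end{equation}
for all maps $\varphi$ from $\Theta$ into a Hilbert space. Here $v
\sim v'$ means that $v$ and $v'$ are adjacent.

The group $G$ {\em contains an expander weakly} if there are an
expander and, for each of its graphs $\Theta$, a map $\iota : \Theta
\to G$ such that these maps have a common Lipschitz constant and the
numbers
\[
\mu(\Theta) := \max_{g \in G} |\iota^{-1}(g)|
\]
satisfy $\mu(\Theta)/|\Theta| \to 0$ as $|\Theta| \to \infty$. This
holds in particular if the graphs of an expander are subgraphs of a
Cayley graph of $G$. After enlarging the generating set of $G$, we
may and always will assume that
\begin{equation} \label{e2.4}
\iota(v)^{-1} \iota(v') \in B_1 \quad \mbox{whenever} \; v \sim v'.
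\end{equation}
The only deep result needed for our counterexample is the following;
see \cite[Theorem 4]{Osa1}. The groups of \cite{Gro} would serve
equally well.

\begin{theo} \label{t2.2}
There is a finitely generated group whose Cayley graph contains an
isometrically embedded expander.
\end{theo}

We shall also use two classical facts. The kernel $\exp(-t^2 \|u -
u'\|^2/2)$ is positive semidefinite on every Euclidean space
\cite{Sch}. Further, positive semidefinite matrices $\sigma, \,
\sigma'$ satisfy the Powers--St\o rmer inequality \cite{PoS}
\begin{equation} \label{e2.5}
\|\sigma^{1/2} - (\sigma')^{1/2}\|_2^2 \le \|\sigma - \sigma'\|_1,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm and $\|\cdot\|_1$
the trace norm.

\section{Finite sections of a group} \label{s3}
\subsection{The trouble at the boundary} \label{ss31}

If $q_n$ is an $n$-faithful finite quotient for every $n$, then the
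sequences $(q_n(w))_{n \ge 1}$ with $w \in F$ form a residually
finite group which maps onto $G$. But arbitrary completions, as in
Lemma \ref{l2.1}, give no control over the kernel.

For example, let $G = \sZ^2$ with standard generators $s$ and $t$,
and use the square $\{-n, \ldots, n\}^2$ in place of the ball. Let
$t$ add 1 to the second coordinate modulo $2n+1$. Let $s$ add 1 to
the first coordinate, except that it sends $(n, j)$ to $(-n, -j)$.
The resulting quotient is $n$-faithful, but the relator $s t s^{-1}
t^{-1}$ sends $(n, j)$ to $(n, j-2)$, again modulo $2n+1$. It thus
defines a sequence of infinite order.

For $\sZ^2$, periodic boundary conditions remove the problem. For a
group without finite quotients they are not available. We shall
instead start from a finite quotient which is faithful at one scale
and refine it to an arbitrarily large scale, with almost no change in
the relations between the short relators.

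\subsection{Local coordinates} \label{ss32}

In this and the next subsection we fix an integer $k \ge 1$ and an
$11k$-faithful finite quotient $q : F \to Q$. For $x \in Q$ and $w
\in F$, we abbreviate $x q(w)$ to $xw$. Set
\[
L := q(N_{11k}), \qquad Y := Q/L, \qquad [x] := xL \in Y.
\]
Let $\sF_2[G]$ be the group algebra of $G$ over the field with two
elements. Define $e : Q \to \sF_2[G]$ by
\[
e(x) := \left\{
\begin{array}{ll}
\pi(w)^{-1} & \mbox{if} \; x = lw \; \mbox{with} \; l \in L \;
\mbox{and} \; w \in F_{2k+1}, \\
0 & \mbox{if $x$ has no such representation.}
\end{array} \right.
\]
This is unambiguous. For if $lw = l'w'$, then $w(w')^{-1}$ has length
at most $4k+2 \le 11k$ and its image under $q$ lies in $L$, so that
$\pi(w) = \pi(w')$ by (\ref{e2.2}).

Since $e(lx) = e(x)$ for $l \in L$, we can define
\[
e_y(x) := e(z^{-1} x) \quad \mbox{for} \; y = [z] \in Y \;
\mbox{and} \; x \in Q.
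\]
One may think of $e_y(x)$ as the position of $y$ as seen from $x$,
with the value 0 if $y$ is out of sight. By definition,
\begin{equation} \label{e3.1}
e_{[x]}(xw) = \pi(w)^{-1} \quad \mbox{for} \; w \in F_{2k+1}.
\end{equation}
The change of these coordinates along an edge is recorded by
\begin{equation} \label{e3.2}
c_y(x, s) := e_y(x) + \pi(s) \, e_y(xs) \in \sF_2[G], \qquad
x \in Q, \; s \in S, \; y \in Y.
\end{equation}

\begin{lemma} \label{l3.1}
Let $x \in Q$, $s \in S$ and $y \in Y$. \\[1mm]
$(a)$ If $h \in N_{3k}$, then $[xh] = [x]$ and $c_y(xh, s) =
c_y(x, s)$. \\[1mm]
$(b)$ If $w \in F_{2k}$, then $c_{[x]}(xw, s) = 0$.
\end{lemma}
{\bf Proof.} $(a)$ Let first $h \in N_{3k+2}$. For $l \in L$ and $w
\in F_{2k+1}$ we have $lwh = l \, (whw^{-1}) \, w$, and $whw^{-1}$
lies in $N_{7k+4} \subseteq N_{11k}$ by (\ref{e2.1}). Hence $e(lwh) =
e(lw)$. In particular, the support of $e$ is invariant under right
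multiplication by the group $N_{3k+2}$, and then so is its
complement. Thus $e$, and with it every $e_y$, is right invariant
under $N_{3k+2}$.

Now let $h \in N_{3k}$. Then $h$ and $s^{-1} h s$ both belong to
$N_{3k+2}$, so that $e_y(xh) = e_y(x)$ and $e_y(xhs) = e_y(xs)$. This
gives the second identity. The first one holds because $q(h) \in L$.
\\[2mm]
$(b)$ Both $w$ and $ws$ lie in $F_{2k+1}$. Since the characteristic
is 2, (\ref{e3.1}) yields
\[
c_{[x]}(xw, s) = \pi(w)^{-1} + \pi(s) \pi(ws)^{-1} = 0,
\]
as claimed. \hfill \qed

\subsection{The truncated transition operators} \label{ss33}

Let $n \ge 1$, and let $P_n$ be the linear projection on $\sF_2[G]$
which fixes the elements of $B_n$ and annihilates all other elements
of $G$. Consider the finite vector space
\[
V := (\im P_n)^Y
\]
of all families $\omega = (\omega_y)_{y \in Y}$ with entries in $\im
P_n$. Operators on $V$ will be written to the right of their
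arguments. For $x \in Q$ and $s \in S$, define $J(x, s)$ and
$T(x, s)$ by
\begin{equation} \label{e3.3}
\left( \omega J(x, s) \right)_y := P_n \left( \omega_{[x]} \,
c_y(x, s) \right), \qquad T(x, s) := I + J(x, s).
\end{equation}
So $J(x, s)$ reads only the entry with index $[x]$, and its matrix
entries are finite sections of multiplication operators on
$\sF_2[G]$. The point of the next lemma is that it holds for all $n$.

\begin{lemma} \label{l3.2}
Let $x \in Q$. \\[1mm]
$(a)$ $T(xhw, s) = T(xw, s)$ for all $h \in N_k$, $w \in F_k$ and
$s \in S$. \\[1mm]
$(b)$ The operators $T(xw, s)$ with $w \in F_k$ and $s \in S$ commute
with each other, and their squares are equal to $I$.
\end{lemma}
{\bf Proof.} We have $xhw = xw \, (w^{-1} h w)$ with $w^{-1} h w \in
N_{3k}$. Hence $(a)$ follows from Lemma \ref{l3.1} $(a)$.

For $(b)$, let $w, \, w' \in F_k$ and $s, \, s' \in S$. Since $xw' =
xw \, (w^{-1} w')$ and $w^{-1} w' \in F_{2k}$, Lemma \ref{l3.1} $(b)$
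gives $c_{[xw]}(xw', s') = 0$. Consequently, for every $\omega \in
V$, the entry of $\omega J(xw', s')$ with index $[xw]$ is zero. This
is the only entry read by $J(xw, s)$, whence
\[
J(xw', s') \, J(xw, s) = 0.
\]
Therefore $T(xw', s') \, T(xw, s) = I + J(xw', s') + J(xw, s)$. The
right-hand side is symmetric in the pairs $(w, s)$ and $(w', s')$,
and it equals $I$ if they coincide. \hfill \qed \\[3mm]
In particular, every $T(x, s)$ is invertible. Thus the formula
\begin{equation} \label{e3.4}
(x, \omega) \cdot s := (xs, \, \omega T(x, s)), \qquad s \in S,
\end{equation}
defines permutations of the finite set $Q \times V$ and, hence, a
right action of $F$. Let $q'$ be the finite quotient associated with
this action.

\begin{prop} \label{p3.3}
The finite quotient $q'$ is $n$-faithful, and
\begin{equation} \label{e3.5}
\ker q \cap N_k^{(2)} \subseteq \ker q' \subseteq \ker q.
\end{equation}
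\end{prop}
{\bf Proof.} We start with (\ref{e3.5}). The second inclusion is seen
from the first component of (\ref{e3.4}). For the first one, write
the action of $w \in F$ as $(x, \omega) \cdot w = (xw, \, \omega
T(x, w))$. Then
\begin{equation} \label{e3.6}
T(x, ww') = T(x, w) \, T(xw, w'), \qquad
T(x, s^{-1}) = T(xs^{-1}, s)^{-1}.
\end{equation}
Fix $x \in Q$, and let ${\mathcal T}_x$ be the group generated by the
operators in Lemma \ref{l3.2} $(b)$. All squares in ${\mathcal T}_x$
are trivial.

Let $m \in N \cap F_k$ and $h \in N_k$. By (\ref{e3.6}), $T(xh, m)$
is a product of factors $T(xhw, s)^{\pm 1}$, one for each letter of
$m$, where $w \in F_k$ is an initial segment of $m$ and $s \in S$.
These factors do not depend on $h$ by Lemma \ref{l3.2} $(a)$. Hence
$T(xh, m) = T(x, m) \in {\mathcal T}_x$. Every element of $N_k$ is a
product $m_1 \ldots m_l$ of elements of the symmetric set $N \cap
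F_k$, and (\ref{e3.6}) now gives
\[
T(x, m_1 \ldots m_l) = T(x, m_1) \ldots T(x, m_l).
\]
Thus $h \mapsto T(x, h)$ is a homomorphism from $N_k$ into
${\mathcal T}_x$, and it is trivial on $N_k^{(2)}$. Since $x$ was
arbitrary, the elements of $\ker q \cap N_k^{(2)}$ fix every point of
$Q \times V$.

It remains to check that $q'$ is $n$-faithful. For $x \in Q$ and $g
\in G$, put
\[
\zeta(x, g) := \left( x, \, \left( P_n (g \, e_y(x))
\right)_{y \in Y} \right) \in Q \times V.
\]
If $g \in B_n$, then the entry of $\zeta(x, g)$ with index $[x]$ is
$g$, by (\ref{e3.1}). In this case, the entry of $\zeta(x, g) \cdot
s$ with index $y$ is
\[
P_n (g \, e_y(x)) + P_n (g \, c_y(x, s)) = P_n (g \pi(s) \,
e_y(xs)).
\]
This proves that
\[
\zeta(x, g) \cdot s = \zeta(xs, \, g \pi(s)) \quad \mbox{for} \;
g \in B_n \; \mbox{and} \; s \in S.
\]
Reading this identity backwards, we get $\zeta(x, g) \cdot s^{-1} =
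\zeta(xs^{-1}, \, g \pi(s)^{-1})$ whenever $g \pi(s)^{-1} \in B_n$.
All initial segments of a word in $F_n$ have their images in $B_n$.
Hence
\begin{equation} \label{e3.7}
\zeta(x, 1) \cdot w = \zeta(xw, \, \pi(w)) \quad \mbox{for} \;
x \in Q \; \mbox{and} \; w \in F_n.
\end{equation}
It follows that the set $\{ \zeta(x, 1) : x \in Q \}$ is invariant
under $N \cap F_n$ and thus under $N_n$. Now let $w \in F_n$ and
$q'(w) \in q'(N_n)$. Then $\zeta(1, 1) \cdot w$ belongs to this set,
which by (\ref{e3.7}) means that $\zeta(q(w), \pi(w)) = \zeta(q(w),
1)$. Comparing the entries with index $[q(w)]$, we find $\pi(w) = 1$.
\hfill \qed

\section{The finite sections group $\Gamma$} \label{s4}
\subsection{The limit homomorphism and its kernel} \label{ss41}

By a {\em tower} we mean a sequence of finite quotients $q_i : F \to
Q_i$, $i \ge 1$, together with integers $r_1 < r_2 < \ldots$ such
that, for every $i$,
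\begin{enumerate}
\item[(T1)] $r_i \ge 11 i$, and $q_i$ is $r_i$-faithful;
\item[(T2)] $\ker q_i \cap N_i^{(2)} \subseteq \ker q_{i+1}
\subseteq \ker q_i$.
\end{enumerate}
Towers exist for every $G$. Lemma \ref{l2.1} provides $q_1$, and
Proposition \ref{p3.3} with $k := i$ and $n := r_{i+1}$ leads from
$q_i$ to $q_{i+1}$. It will matter in Section \ref{s5} that $r_{i+1}$
can be chosen as large as we like {\em after} $q_i$ has been fixed.

Given a tower, write $\overline{w} := (q_i(w))_{i \ge 1}$ for $w \in
F$, and let
\[
\Gamma := \{ \overline{w} : w \in F \} \subseteq \prod_{i \ge 1} Q_i.
\]
By (\ref{e3.7}), the element $\pi(w)$ can be read off from every
sufficiently late term of $\overline{w}$. The map $W$ in the
following theorem is thus the counterpart of the strong limit in
\cite{Roc}.

\begin{theo} \label{t4.1}
For every tower, the group $\Gamma$ is residually finite and
generated by $|S|$ elements, and
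\[
W : \Gamma \to G, \qquad \overline{w} \mapsto \pi(w)
\]
is a well-defined epimorphism with locally finite kernel. In
particular, every group with $d$ generators is the quotient of a
residually finite group with $d$ generators by a locally finite
normal subgroup.
\end{theo}
{\bf Proof.} The group $\Gamma$ is a quotient of $F$ and a subgroup
of a product of finite groups, which gives the first two assertions.
If $\overline{w} = 1$, choose $i$ with $w \in F_{r_i}$. Then $w \in
N$ by (T1). Hence $W$ is a well-defined epimorphism, and its kernel
is the image of $N$ in $\Gamma$.

Every finite subset of this kernel lies in the image of some $N_j$.
So it suffices to show that these images are finite. Put $U := \ker
q_j \cap N_j^{(2)}$, a subgroup of finite index in $N_j$. For $i \le
j$ we have $U \subseteq \ker q_i$, since the kernels decrease. If $i
\ge j$ and $U \subseteq \ker q_i$, then
\[
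U \subseteq \ker q_i \cap N_i^{(2)} \subseteq \ker q_{i+1}
\]
by (T2). By induction, $U$ lies in the kernel of every $q_i$. Thus
the image of $N_j$ in $\Gamma$ is finite. \hfill \qed

\subsection{Amenable and periodic groups} \label{ss42}

Many properties are insensitive to a locally finite kernel, and for
these Theorem \ref{t4.1} yields residually finite covers within the
same class.

\begin{coro} \label{c4.2}
Every countable group $G_0$ is the quotient of a countable residually
finite group $\Gamma_0$ by a locally finite normal subgroup, and
$\Gamma_0$ can be chosen finitely generated if $G_0$ is. If $G_0$ is
amenable, elementary amenable, periodic, or without non-abelian free
subgroups, then $\Gamma_0$ has the same property.
\end{coro}
{\bf Proof.} By \cite{HNN}, $G_0$ is a subgroup of a finitely
generated group $G$. We take $G = G_0$ if $G_0$ is finitely
generated. Then $\Gamma_0 := W^{-1}(G_0)$ satisfies the first
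assertion. Each of the four classes in the second assertion contains
the locally finite groups and is closed under extensions.
\hfill \qed

\section{The extended finite sections group $\Delta$} \label{s5}
\subsection{Definition of the extended group} \label{ss51}

An expander in $G$ need not lift to an expander in $\Gamma$. We
therefore add a generator whose conjugates remember positions in $G$.
Given a tower, put $L_i := q_i(N_{r_i})$, and let $A_i$ be the vector
space over $\sF_2$ with basis $Q_i/L_i$. The group $Q_i$ acts on
$A_i$ by left translation, and so $\Gamma$ acts on $\prod A_i$. Let
\[
a := (L_i)_{i \ge 1} \in \prod_{i \ge 1} A_i
\]
be the sequence of the basis vectors given by the trivial cosets, and
let $A$ be the linear span of the orbit $\Gamma a$. We define
\[
\Delta := A \rtimes \Gamma, \qquad (b, x)(b', x') := (b + xb', \,
xx').
\]
This group is generated by $(a, 1)$ and the elements $(0,
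\overline{s})$ with $s \in S$, and we use the corresponding word
length. It is residually finite, being a subgroup of the product of
the finite groups $A_i \rtimes Q_i$. The epimorphism $(b, x) \mapsto
W(x)$ from $\Delta$ onto $G$ has the kernel $A \rtimes \ker W$. This
is an extension of locally finite groups and therefore locally
finite.

\begin{lemma} \label{l5.1}
$(a)$ If $x, \, x' \in \Gamma$ and $xa = x'a$, then $W(x) = W(x')$.
\\[1mm]
$(b)$ If $i \ge 2$ and $w \in N_{r_i} \cap \ker q_{i-1}$, then
$\overline{w} a = a$.
\end{lemma}
{\bf Proof.} The equality $\overline{w} a = a$ means that $q_j(w) \in
L_j$ for all $j$. For $(a)$, write $x^{-1} x' = \overline{w}$, choose
$j$ with $w \in F_{r_j}$, and apply (T1). In $(b)$, we have $q_j(w) =
1$ for $j < i$ and $w \in N_{r_j}$ for $j \ge i$. \hfill \qed \\[3mm]
Suppose now that $G$ contains an expander weakly. We call a tower
{\em sparse} if, for every $i \ge 2$, there are a graph $\Theta_i$ of
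the expander and an integer $R_i$ such that
\begin{equation} \label{e5.1}
|\Theta_i| \ge i \cdot 9^{|Q_{i-1}|} \mu(\Theta_i), \qquad
\iota(\Theta_i) \subseteq B_{R_i}, \qquad r_i \ge 4 R_i + 1.
\end{equation}
Sparse towers exist: once $q_{i-1}$ is known, we choose $\Theta_i$,
$R_i$, $r_i$ and $q_i$, in this order. We can now state our principal
result.

\begin{theo} \label{t5.2}
Let $G$ contain an expander weakly, and let $\Delta$ be the extended
group of a sparse tower. Then $\Delta$ does not embed coarsely into
any Hilbert space.
\end{theo}
In combination with Theorem \ref{t2.2}, this answers the question
raised in the introduction.
\begin{coro} \label{c5.3}
There is a finitely generated residually finite group which does not
embed coarsely into any Hilbert space.
\end{coro}
We prove Theorem \ref{t5.2} in Section \ref{ss53}, after a
preparation which concerns graphs only.

\subsection{Multi-valued maps on expanders} \label{ss52}

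A 1-Lipschitz map from an expander into a Hilbert space sends a fixed
proportion of the vertices into a set of bounded diameter. We need a
version for maps with $m$ values at each vertex. The proportion may
depend on $m$, but it is essential that the diameter does not.

\begin{prop} \label{p5.4}
Let $\Theta$ be a finite graph which satisfies $(\ref{e2.3})$, let
$\Omega$ be a set with $m \ge 1$ elements, and let $u_{v, \alpha}$,
$(v, \alpha) \in \Theta \times \Omega$, be vectors in a Euclidean
space. Suppose that, whenever $v \sim v'$, there is a permutation
$\tau$ of $\Omega$ with
\[
\|u_{v, \alpha} - u_{v', \tau(\alpha)}\| \le 1 \quad \mbox{for all}
\; \alpha \in \Omega.
\]
Then there are a set $\Theta' \subseteq \Theta$ with $|\Theta'| \ge
|\Theta|/(2 \cdot 9^m)$ and elements $\alpha(v) \in \Omega$, $v \in
\Theta'$, such that
\[
\|u_{v, \alpha(v)} - u_{v', \alpha(v')}\| \le 400 \kappa^2 \quad
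\mbox{for all} \; v, \, v' \in \Theta'.
\]
\end{prop}
{\bf Proof.} Put $t := 1/(256 \kappa^2)$. Since the Gaussian kernel
is positive semidefinite, there are real unit vectors $\xi_p$, $p \in
\Theta \times \Omega$, with
\begin{equation} \label{e5.2}
\langle \xi_p, \xi_{p'} \rangle = \exp \left( -t^2 \|u_p -
u_{p'}\|^2/2 \right).
\end{equation}
From $1 - \exp(-\lambda) \le \lambda$ we get $\|\xi_p - \xi_{p'}\|
\le t \|u_p - u_{p'}\|$. Consider the positive semidefinite matrices
\[
\sigma_v := \frac{1}{m} \sum_{\alpha \in \Omega} \xi_{v, \alpha} \,
\xi_{v, \alpha}^*, \qquad v \in \Theta.
\]
Unit vectors $\xi, \, \xi'$ satisfy $\|\xi \xi^* - \xi' (\xi')^*\|_1
\le 2 \|\xi - \xi'\|$. For $v \sim v'$, we pair the summands of
$\sigma_v$ and $\sigma_{v'}$ by means of $\tau$ and use (\ref{e2.5})
to obtain
\[
\|\sigma_v^{1/2} - \sigma_{v'}^{1/2}\|_2^2 \le \|\sigma_v -
\sigma_{v'}\|_1 \le 2t.
\]
Apply (\ref{e2.3}) to the map $v \mapsto \sigma_v^{1/2}$. It follows
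that there is a vertex $v_0$ with
\[
\frac{1}{|\Theta|} \sum_{v \in \Theta} \|\sigma_v^{1/2} -
\sigma_{v_0}^{1/2}\|_2^2 \le 2 t \kappa^2 = \frac{1}{128}.
\]
Hence $\|\sigma_v^{1/2} - \sigma_{v_0}^{1/2}\|_2^2 \le 1/64$ for at
least half of the vertices $v$. Call these vertices good.

Let $\Pi$ be the orthogonal projection onto the range of
$\sigma_{v_0}$. Its rank is at most $m$. For good $v$,
\[
\frac{1}{m} \sum_{\alpha \in \Omega} \|(I - \Pi) \xi_{v, \alpha}\|^2
= \|(I - \Pi) \sigma_v^{1/2}\|_2^2
= \|(I - \Pi) (\sigma_v^{1/2} - \sigma_{v_0}^{1/2})\|_2^2
\le \frac{1}{64}.
\]
So we can choose $\alpha(v)$ such that $\eta_v := \xi_{v, \alpha(v)}$
satisfies $\|(I - \Pi) \eta_v\| \le 1/8$.

By a comparison of volumes, the unit ball of $\im \Pi$ can be covered
by at most $9^m$ balls of radius $1/4$. Hence there is a set
$\Theta'$ of at least $|\Theta|/(2 \cdot 9^m)$ good vertices for
which all vectors $\Pi \eta_v$ lie in the same ball. For $v, \, v'
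\in \Theta'$ we then have
\[
\|\eta_v - \eta_{v'}\| \le 1/8 + 1/2 + 1/8 < 1,
\]
and so $\langle \eta_v, \eta_{v'} \rangle > 1/2$. By (\ref{e5.2}),
the distance between $u_{v, \alpha(v)}$ and $u_{v', \alpha(v')}$ is
at most $\sqrt{2 \log 2}/t$, which is less than $400 \kappa^2$.
\hfill \qed

\subsection{Proof of Theorem \ref{t5.2}} \label{ss53}

Assume that $f$ is a coarse embedding of $\Delta$ into a Hilbert
space. After multiplying $f$ by a positive constant, we have
(\ref{e1.1}) with $\rho_+(1) \le 1$. Let $\kappa$ be the Poincar\'e
constant of the expander, put $M := 400 \kappa^2$, and set
\[
E := \left\{ W(x) : x \in \Gamma, \; \rho_-(|(xa, 1)|) \le 2M + 1
\right\} \subseteq G.
\]
Only finitely many elements $\delta \in \Delta$ satisfy
$\rho_-(|\delta|) \le 2M+1$, and $xa$ determines $W(x)$ by Lemma
\ref{l5.1} $(a)$. Thus $E$ is finite. We fix an integer $i \ge 2$
with
\begin{equation} \label{e5.3}
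i > 2 |E|
\end{equation}
and write $\Theta := \Theta_i$ and $R := R_i$.

\paragraph{Step 1: Lifting the graph.} Let $K$ be the image of
$N_{2R+1}$ in $\Gamma$. This group is finite by Theorem \ref{t4.1}.
The sequences in $K$ whose $(i-1)$th term is trivial form a normal
subgroup $Z$ of $K$. Put $\Omega := K/Z$, and note that $m :=
|\Omega| \le |Q_{i-1}|$. For every $v \in \Theta$, choose $w_v \in
F_R$ with $\pi(w_v) = \iota(v)$. For $p = (v, \alpha) \in \Theta
\times \Omega$, let
\[
X_p := \{ h \overline{w_v} : h \in \alpha \} \subseteq \Gamma.
\]
This set has $|Z|$ elements, and $W$ maps each of them to $\iota(v)$.

If $z \in Z$, then $z = \overline{w}$ with some $w \in N_{2R+1} \cap
\ker q_{i-1}$. By (\ref{e2.1}) and (\ref{e5.1}), the word $w_v^{-1} w
w_v$ lies in $N_{r_i} \cap \ker q_{i-1}$. Hence $z \overline{w_v} a =
\overline{w_v} a$ by Lemma \ref{l5.1} $(b)$. Consequently, the vector
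\[
a_p := xa, \qquad x \in X_p,
\]
does not depend on the choice of $x$.

Let $v \sim v'$. By (\ref{e2.4}), there is an $s \in F_1$ with
$\iota(v) \pi(s) = \iota(v')$. Then $w_v s w_{v'}^{-1}$ belongs to $N
\cap F_{2R+1}$, so its image in $\Gamma$ lies in $K$. Right
multiplication by this image is a permutation $\tau$ of $\Omega$, and
\begin{equation} \label{e5.4}
X_{v, \alpha} \, \overline{s} = X_{v', \tau(\alpha)} \quad
\mbox{for all} \; \alpha \in \Omega.
\end{equation}

\paragraph{Step 2: Construction of a multi-valued map.} Let $A'$ be
the finite subgroup of $A$ generated by the vectors $a_p$, and let
$\widehat{A'}$ be the set of its characters $\chi : A' \to \{1,
-1\}$. For $x \in \Gamma$ and $p \in \Theta \times \Omega$, put
\[
\widehat{f}(\chi, x) := \frac{1}{|A'|} \sum_{b \in A'} \chi(b)
f(b, x), \qquad
u_p(\chi) := \Big( \frac{1}{|Z|} \sum_{x \in X_p}
\|\widehat{f}(\chi, x)\|^2 \Big)^{1/2}.
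\]
We regard $u_p$ as a vector in the real space $l^2(\widehat{A'})$.

Let $v \sim v'$, and let $p = (v, \alpha)$ and $p' = (v',
\tau(\alpha))$ be as in (\ref{e5.4}). The reverse triangle inequality
and Parseval's identity yield
\begin{eqnarray*}
\|u_p - u_{p'}\|^2 & \le & \frac{1}{|Z|} \sum_{x \in X_p}
\sum_{\chi \in \widehat{A'}} \|\widehat{f}(\chi, x) -
\widehat{f}(\chi, x \overline{s})\|^2 \\
& = & \frac{1}{|Z| \, |A'|} \sum_{x \in X_p} \sum_{b \in A'}
\|f(b, x) - f(b, x \overline{s})\|^2 \; \le \; 1,
\end{eqnarray*}
because $(b, x \overline{s}) = (b, x)(0, \overline{s})$. So
Proposition \ref{p5.4} applies. It provides a set $\Theta' \subseteq
\Theta$ and indices $p(v) = (v, \alpha(v))$ such that
\begin{equation} \label{e5.5}
\|u_{p(v)} - u_{p(v')}\| \le M \quad \mbox{for all} \; v, \, v' \in
\Theta',
\end{equation}
and, by (\ref{e5.1}),
\begin{equation} \label{e5.6}
|\Theta'| \ge \frac{|\Theta|}{2 \cdot 9^m} \ge \frac{i}{2} \,
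\mu(\Theta).
\end{equation}

\paragraph{Step 3: The set $\Theta'$ is small.} For $b' \in A'$, let
$\Pi_{b'}$ be the coordinate projection in $l^2(\widehat{A'})$ which
belongs to the set of all $\chi$ with $\chi(b') = -1$. The function
$b \mapsto f(b + b', x) - f(b, x)$ has the Fourier coefficients
$(\chi(b') - 1) \widehat{f}(\chi, x)$. Hence, for every $p$,
\begin{equation} \label{e5.7}
4 \, \|\Pi_{b'} u_p\|^2 = \frac{1}{|Z| \, |A'|} \sum_{x \in X_p}
\sum_{b \in A'} \|f(b + b', x) - f(b, x)\|^2.
\end{equation}
Let $v, \, v' \in \Theta'$, and put $p := p(v)$, $p' := p(v')$ and
$b' := a_{p'}$. For $x \in X_{p'}$ we have $(b + b', x) = (b, x)(a,
1)$. So (\ref{e5.7}), with $p'$ in place of $p$, gives $2 \|\Pi_{b'}
u_{p'}\| \le 1$. Together with (\ref{e5.5}), this implies
\[
2 \, \|\Pi_{b'} u_p\| \le 2M + 1.
\]
Using (\ref{e5.7}) once more, we find $x \in X_p$ and $b \in A'$ with
\[
\|f(b + b', x) - f(b, x)\| \le 2M + 1.
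\]
Choose any $x' \in X_{p'}$. Then $b' = x'a$, and
\[
(b, x)^{-1} (b + b', x) = (x^{-1} x' a, \, 1).
\]
By the lower estimate in (\ref{e1.1}) and the definition of $E$,
\[
\iota(v)^{-1} \iota(v') = W(x^{-1} x') \in E.
\]
Keep $v$ fixed and let $v'$ vary. We see that $\iota(\Theta')
\subseteq \iota(v) E$, whence $|\Theta'| \le |E| \, \mu(\Theta)$.
Comparison with (\ref{e5.6}) gives $i \le 2|E|$, which contradicts
(\ref{e5.3}). \hfill \qed

\subsection{Consequences of Theorem \ref{t5.2}} \label{ss54}

\paragraph{Exactness and soficity.} Since exact groups embed coarsely
\cite{Oza}, the groups of Theorem \ref{t5.2} are not exact. So
Corollary \ref{c5.3} contains the existence of residually finite
non-exact groups proved in \cite{Osa2}. Since residually finite
groups are sofic, it also shows that sofic groups need not embed
coarsely into Hilbert space.

\paragraph{Periodic examples.} Coulon and Gruber \cite{CoG} proved
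that, for every sufficiently large odd $n$, there is a finitely
generated group satisfying the law $g^n = 1$ whose Cayley graph
contains an embedded expander. Take this group for $G$. The kernel of
$\Delta \to G$ is locally finite, so $\Delta$ is periodic, and we
obtain the following.

\begin{coro} \label{c5.5}
There is a finitely generated residually finite periodic group which
does not embed coarsely into any Hilbert space.
\end{coro}

\paragraph{Box spaces.} Deng, Guo, Wang and Zhang \cite[Theorem
1.1]{DGWZ} showed that a box space of a finitely generated residually
finite group admits a coarse embedding at infinity into Hilbert
space, in the sense of that paper, if and only if the group embeds
coarsely. Hence no box space of $\Delta$ admits such an embedding.

\paragraph{An open question.} The proof of Theorem \ref{t5.2} uses an
expander in the quotient $G$. It does not produce one in $\Delta$,
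and by \cite{ArT} a group without a coarse embedding need not contain
an expander weakly. Is there a finitely generated residually finite
group which does contain one?

\end{document}
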